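# Homotopy types and the $E_n$-algebra of cochains

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Mandell, a nilpotent space of finite type is determined by the $E_\infty$-algebra of its integral cochains. We prove that a finite stage of this structure suffices to recover each Postnikov section. For a simply connected space, the $E_n$-algebra of integral cochains determines the $n$-type, and it determines the homotopy type in dimension at most $n+1$. Over $\overline{\mathbb F}_p$, we prove that Mandell's embedding theorem remains valid for $E_n$-algebras in dimension less than $n$, and this bound is optimal. Both results follow from a lifting theorem for morphisms of $E_n$-algebras, in which the unit serves as a boundary condition.

## Introduction

This paper deals with the amount of commutativity needed to recover a space from its cochains.

The cochain complex $C^*(X;R)$ is an $E_\infty$-algebra, and hence an $E_n$-algebra for every $n$. Mandell proved that the $E_\infty$-structure is a complete invariant of nilpotent spaces of finite type, both $p$-adically for $R=\overline{\mathbb F}_p$ [M1] and integrally for $R=\mathbb Z$ [M2]. Later versions of the $p$-adic theorem remove the finite type hypothesis [BB, PRY], but they still use the whole $E_\infty$-structure.

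The problem we address is whether a finite value of $n$ suffices. Over $\mathbb Q$, the associative structure is already enough, by Campos, Petersen, Robert-Nicoud and Wierstra [CPRW]. Over $\mathbb Z$ and in characteristic $p$, most known results go in the opposite direction. Heuts and Land [HL], confirming a formality conjecture of Mandell, prove that the cochains of an $n$-fold suspension form a trivial $E_n$-algebra. Horel [Ho] proves $E_2$-formality for spaces with even polynomial cohomology. Thus no single $n$ works for all spaces.

On the positive side, the fundamental group or its completion can be extracted from the Hopf structure of the cobar or bar construction [RWZ, P]. We know of no earlier result which recovers the higher Postnikov sections, $k$-invariants included, from a finite stage. A degree count does not give such a result. In characteristic $p$, operations of arbitrarily large arity and degree act nontrivially on the cochains of a finite complex, as the iterates of the Steenrod operation $P^0$ show.

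### Sketch of the results

A *nilpotent space of finite type* is a connected nilpotent CW complex whose integral homology is finitely generated in each degree. Its $m$-type is its Postnikov section with homotopy groups in degrees $\le m$. Our main result is the following.

**Theorem A.** *Let $n\ge2$. Let $X$ and $Y$ be nilpotent spaces of finite type such that $C^*(X;\mathbb Z)$ and $C^*(Y;\mathbb Z)$ are equivalent as $E_n$-algebras.*

(a) *The spaces $X$ and $Y$ have the same $(n-1)$-type. If $\dim X\le n$, then they are homotopy equivalent.*

(b) *If the spaces are simply connected, then they have the same $n$-type. If moreover $\dim X\le n+1$, then they are homotopy equivalent.*

For instance, the homotopy type of a simply connected closed manifold of dimension $d\ge3$ is determined by its $E_{d-1}$-algebra of cochains. Assertion (b) fails in dimension $n+4$ (see 3.5).

In the $p$-adic setting we also control morphisms. We write $Y_p$ for the $p$-completion of $Y$, and $\operatorname{Map}_n$ for mapping spaces of $E_n$-algebras.

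**Theorem B.** *Let $k=\overline{\mathbb F}_p$ and $n\ge1$. Let $Y$ be a nilpotent space of finite type.*

(a) *The natural map $Y_p\to\operatorname{Map}_n(C^*(Y;k),k)$ induces an equivalence of $(n-1)$-types. In particular, the $E_n$-algebra $C^*(Y;\mathbb F_p)$ determines the $(n-1)$-type of $Y_p$.*

(b) *The cochain functor gives a bijection*
$$[X,Y_p]\xrightarrow{\ \simeq\ }\pi_0\operatorname{Map}_n\bigl(C^*(Y;k),C^*(X;k)\bigr)$$
*for every CW complex $X$ of dimension $<n$. If $Y$ is an $(n-1)$-type, then this holds for every $X$.*

Assertion (b) fails for $X=Y=S^n$. Both theorems rest on a general statement, in which $S^n\otimes A$ denotes the tensor of a commutative algebra with a sphere.

**Theorem C.** *Let $A$ be an $E_\infty$-algebra in a presentably symmetric monoidal $\infty$-category. Assume that the fold map $S^n\otimes A\to A$ is an equivalence. Then, for every $E_\infty$-algebra $T$, the map $\operatorname{Map}_\infty(A,T)\to\operatorname{Map}_n(A,T)$ is an equivalence.*

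Results of this kind are known for étale algebras [HA, §7.5] and for separable algebras [Ra], which satisfy the hypothesis with $n=1$. Our argument in 1.3.2 extends the classical use of separability idempotents.

The language of $\Lambda$-modules and matching maps comes from Fresse's construction of a Hopf $E_\infty$-structure on the bar complex [F]. Fresse collects the coalgebra morphisms $B(A)^{\otimes r}\to B(A)$ into one universal object. Inserting the unit prescribes the boundary values of an operation of arity $r$. The existence and uniqueness of the structure then become lifting problems against matching maps, which he controls by computing an internal hom.

Our argument resembles this scheme, but concerns morphisms rather than operations, with $E_n$-algebras in place of coalgebras. The universal object consists of the spaces $\operatorname{Map}_n(A^{\otimes r},T)$. The internal hom is Lurie's centralizer, which for an augmentation is dual to the $n$-fold bar construction. Under the hypothesis of Theorem C the matching maps are equivalences, so the boundary values leave no choice at all.

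### Further prospects

We do not determine the exact bound in Theorem A(b): the dimensions $n+2$ and $n+3$ remain undecided. We also keep Mandell's hypotheses of nilpotence and finite type throughout.

### Organization

We prove Theorem C in §1, Theorem B in §2 and Theorem A in §3. Each section begins with its main statement and the published results on which it depends.

## 1. Rigid algebras and the lifting of morphisms

### 1.1. Introduction and general conventions

We use $\infty$-categories and follow [HA]. In this section, $\mathcal C$ is a presentable symmetric monoidal $\infty$-category whose tensor product preserves colimits in each variable. A *commutative algebra* is an $E_\infty$-algebra. For a space $K$, the commutative algebra $K\otimes A$ is the colimit of the constant diagram on $K$ with value $A$. The map $K\to *$ induces the *fold map* $K\otimes A\to A$.

We say that $A$ is *$n$-rigid* if the fold map $S^n\otimes A\to A$ is an equivalence. Symmetric monoidal functors which preserve colimits also preserve this property. We prove the following more precise form of Theorem C.

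**Theorem 1.A.** *Let $1\le n<\infty$. Let $A$ and $T$ be commutative algebras, with $A$ $n$-rigid.*

(a) *For every $E_n$-algebra $B$, restriction along the units gives an equivalence*
$$\operatorname{Map}_n(B\otimes A,T)\xrightarrow{\ \simeq\ }\operatorname{Map}_n(B,T)\times\operatorname{Map}_n(A,T).$$

(b) *The map $\operatorname{Map}_\infty(A,T)\to\operatorname{Map}_n(A,T)$ is an equivalence.*

We deduce (b) from (a) in 1.2, and we prove (a) in 1.3.

### 1.2. The $\Lambda$-module of morphisms

**1.2.1. Unit insertions and matching spaces.** Let $\mathcal D$ be the $\infty$-category of $E_n$-algebras in $\mathcal C$. It is symmetric monoidal, and its unit object is initial. For commutative algebras $A$ and $T$, put
$$M(r)=\operatorname{Map}_n(A^{\otimes r},T),\qquad r\ge0.$$
Inserting units makes $M$ a contravariant functor on finite sets and injections, that is, a $\Lambda$-module in the terminology of [F]. The space $M(0)$ is contractible. Restricting to the proper subsets $S$ of $\{1,\dots,r\}$, respectively to the singletons, gives maps
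$$\mu_r:M(r)\to\lim_{S}M(S),\qquad \rho_r:M(r)\to M(1)^r .$$
The first is the *matching map*.

**1.2.2. Observation.** *The maps $\mu_r$, $r\ge2$, are all equivalences if and only if the maps $\rho_r$, $r\ge 2$, are all equivalences.*

*Proof.* Let $r\ge2$ and suppose that $\rho_s$ is an equivalence for $s<r$. Then the target of $\mu_r$ is $\lim_S M(1)^S$. This limit is $M(1)^r$, because the proper subsets containing a given element form a contractible poset. Thus $\mu_r$ is identified with $\rho_r$, and we conclude by induction. ∎

**1.2.3. Lemma.** *If the matching maps $\mu_r$, $r\ge2$, are equivalences, then so is $\operatorname{Map}_\infty(A,T)\to\operatorname{Map}_n(A,T)$.*

*Proof.* Any $\infty$-category $\mathcal E$ has an associated cocartesian $\infty$-operad $\mathcal E^{\sqcup}$, whose spaces of operations are the products $\prod_i\operatorname{Map}(e_i,e)$. By [HA, Proposition 2.4.3.9], maps from a unital $\infty$-operad to $\mathcal E^{\sqcup}$ are the same as functors on the underlying $\infty$-categories. We use this result three times.

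First, the tensor product of commutative algebras is their coproduct. Hence
$$\operatorname{CAlg}(\mathcal D)\simeq\operatorname{Alg}_{E_n}(\operatorname{CAlg}(\mathcal C))\simeq\operatorname{CAlg}(\mathcal C).$$
Second, we have $\operatorname{CAlg}(\mathcal D^{\sqcup})\simeq\mathcal D$. Third, the $\infty$-operad $\mathcal D^\otimes$ is unital, so the identity of $\mathcal D$ extends to a map of $\infty$-operads $\kappa:\mathcal D^\otimes\to\mathcal D^{\sqcup}$.

The functor induced by $\kappa$ on commutative algebras is the forgetful functor $\operatorname{CAlg}(\mathcal C)\to\mathcal D$. Since $\kappa$ commutes with the insertion of nullary operations, it acts on the space of operations $M(r)$ by $\rho_r$.

Now regard $A$ and $T$ as sections of $\mathcal D^\otimes\to\mathrm{Fin}_*$. We have
$$\operatorname{Map}_{\mathcal D^\otimes}(A\langle r\rangle,T\langle s\rangle)\simeq\coprod_{\alpha:\langle r\rangle\to\langle s\rangle}\ \prod_{j=1}^{s}M(\alpha^{-1}(j)).$$
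By 1.2.2, the functor $\kappa$ induces an equivalence on each of these spaces. The space of natural transformations from $A$ to $T$ is their end [GHN, Proposition 5.1], so $\kappa$ induces an equivalence on it as well. Take the fibre over the identity transformation of $\mathrm{Fin}_*$. We obtain that $\kappa$ induces an equivalence on the space of morphisms of commutative algebras from $A$ to $T$, as required. ∎

Assertion (a) of Theorem 1.A, applied to $B=A^{\otimes r-1}$, shows by induction that every $\rho_r$ is an equivalence. Hence (a) implies (b).

### 1.3. Centralizers

We need the following description of the internal hom of $E_n$-algebras.

**1.3.1. Fact** ([HA, §5.3.1, especially Theorem 5.3.1.30, and Theorem 5.5.3.8], [Fra, §§2–3]). *Let $f:A\to T$ be a morphism of $E_n$-algebras.*

(a) *There is an associative enveloping algebra $U_A$, functorial in $A$, which acts on $A$. If $T$ is regarded as a $U_A$-module through $U_f:U_A\to U_T$, then $f$ is $U_A$-linear. If $A$ is commutative, then $U_A\simeq S^{n-1}\otimes A$, and this algebra acts on $A$ through the fold map.*

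(b) *There is an $E_n$-algebra $Z(f)$, the centralizer of $f$, such that $\operatorname{Map}_n(B,Z(f))$ is naturally the fibre of $\operatorname{Map}_n(B\otimes A,T)\to\operatorname{Map}_n(A,T)$ over $f$.*

(c) *The underlying object of $Z(f)$ is $\operatorname{Hom}_{U_A}(A,T)$. The morphism $Z(f)\to T$ which represents restriction from $B\otimes A$ to $B$ is evaluation at the unit of $A$.*

**1.3.2. Claim.** *Let $A$ and $T$ be commutative, with $A$ $n$-rigid. For every morphism of $E_n$-algebras $f:A\to T$, the morphism $Z(f)\to T$ is an equivalence.*

*Proof.* Put $U=S^{n-1}\otimes A$. The sphere $S^n$ is the union of two discs along $S^{n-1}$, so $A\otimes_UA\simeq S^n\otimes A$. Our hypothesis therefore says that the product $A\otimes_UA\to A$ is an equivalence.

Call a $U$-module $L$ *local* if the evaluation $\operatorname{Hom}_U(A,L)\to L$ is an equivalence. If $L$ is the restriction of an $A$-module, then
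$$\operatorname{Hom}_U(A,L)\simeq\operatorname{Hom}_A(A\otimes_UA,L)\simeq L,$$
so $L$ is local. A retract of a local module is local.

We must show that $T$ is local. Since $f$ is not assumed to be a morphism of commutative algebras, we do not know beforehand that $U$ acts on $T$ through $A$.

As $T$ is commutative, $U_T$ acts on $T$ through the fold map. Hence the $U$-module $T$ is the restriction of the regular $T$-module along the morphism of associative algebras
$$\varphi:U=U_A\xrightarrow{\ U_f\ }U_T\longrightarrow T .$$
In particular, $T$ is a $(U,T)$-bimodule, and the $U$-linear map $f$ extends to a bimodule map $A\otimes_UT\to T$. The composite
$$T=U\otimes_UT\longrightarrow A\otimes_UT\longrightarrow T$$
is the bimodule map which extends the $U$-linear map $U\to A\to T$. The latter preserves the unit, so it is homotopic to $\varphi$. The composite is therefore the identity.

Thus $T$ is a retract of the local module $A\otimes_UT$. We conclude by 1.3.1(c). ∎

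The map in Theorem 1.A(a) is a map of spaces over $\operatorname{Map}_n(A,T)$. On the fibres over $f$ it is $\operatorname{Map}_n(B,Z(f))\to\operatorname{Map}_n(B,T)$, which is an equivalence by the claim. This completes the proof of Theorem 1.A and of Theorem C. ∎

## 2. Cochains in characteristic $p$

### 2.1. Introduction

From now on, algebras are taken in the derived $\infty$-category $D(R)$ of a commutative ring, and degrees are cohomological. The algebra $C^*(X;R)$ is the limit of the constant diagram on $X$ with value $R$. Hence
$$\operatorname{Map}_n(A,C^*(X;R))\simeq\operatorname{Map}(X,\operatorname{Map}_n(A,R)).\tag{2.1}$$
We write $\tau Y$ for the $(n-1)$-type of $Y$. A map is *$m$-connected* if it is bijective on $\pi_i$ for $i<m$ and onto on $\pi_m$. We put $k=\overline{\mathbb F}_p$.

The goal of this section is the following statement, from which we deduce Theorem B in 2.4.

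**Theorem 2.A.** *Let $Y$ be a nilpotent space of finite type.*

(a) *The algebra $C^*(\tau Y;\mathbb F_p)$ is $n$-rigid.*

(b) *The map $\operatorname{Map}_n(C^*(Y;k),k)\to\operatorname{Map}_n(C^*(\tau Y;k),k)$ has $(n-1)$-connected fibres.*

We use two classical results.

**2.1.1. Fact** (Eilenberg–Moore, Dwyer [Dw]). *Let $F\to E\to K$ be a fibre sequence with $K$ connected, and with $F$ and $K$ of finite $\mathbb F_p$-type. If $\pi_1K$ acts nilpotently on each $H_i(F;\mathbb F_p)$, then the natural morphism*
$$C^*(E;\mathbb F_p)\otimes_{C^*(K;\mathbb F_p)}\mathbb F_p\to C^*(F;\mathbb F_p)$$
*is an equivalence.*

**2.1.2. Fact** (Mandell [M1]). *For a nilpotent space of finite type $Y$, there is a natural equivalence $Y_p\simeq\operatorname{Map}_\infty(C^*(Y;k),k)$, given by evaluation at points.*

### 2.2. Iterated bar constructions and rigidity

In this subsection, cochains have coefficients in $\mathbb F_p$.

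**2.2.1. Relative rigidity.** Say that a morphism of commutative algebras $R\to A$ is $n$-rigid if $A$ is $n$-rigid as an algebra in $R$-modules. Such morphisms are stable under base change. The relative tensor is given by
$$S^n\otimes_RA\simeq(S^n\otimes A)\otimes_{S^n\otimes R}R .$$
Consequently, if $R$ and $R\to A$ are $n$-rigid, then so is $A$.

For an augmented commutative algebra $R$, put $BR=\mathbb F_p\otimes_R\mathbb F_p$. We have $S^0\otimes_R\mathbb F_p=BR$. Decomposing spheres into discs gives $S^{j+1}\otimes_R\mathbb F_p\simeq B(S^j\otimes_R\mathbb F_p)$. Hence the augmentation of $R$ is $n$-rigid if and only if $B^{n+1}R\simeq\mathbb F_p$.

**2.2.2. Claim.** *Let $\pi$ be $\mathbb Z$ or a cyclic group of prime order, and let $1\le m<n$. The augmentation of $R=C^*(K(\pi,m+1))$ is $n$-rigid.*

*Proof.* By 2.1.1, we have $B^mR\simeq C^*(K(\pi,1))$. The next bar construction $B^{m+1}R$ is as follows.

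- If $\pi$ has order prime to $p$, then it is $\mathbb F_p$.
- If $\pi=\mathbb Z/p$, then it is the algebra of functions $\mathbb Z/p\to\mathbb F_p$, by 2.1.1.
- If $\pi=\mathbb Z$, then $C^*(K(\mathbb Z,1))\simeq\operatorname{colim}_rC^*(K(\mathbb Z/p^r,1))$. By 2.1.1 again, $B^{m+1}R$ is the algebra of locally constant functions $\mathbb Z_p\to\mathbb F_p$.

In each case, $B^{m+1}R$ is concentrated in degree $0$, and its augmentation is a localization at a set of idempotents. Therefore $B^jR\simeq\mathbb F_p$ for all $j\ge m+2$. Since $n+1\ge m+2$, the claim follows from 2.2.1. ∎

**2.2.3. Proof of Theorem 2.A(a).** The space $\tau Y$ is the top of a finite tower which starts from a point. In this tower, each stage $Y''$ is the homotopy fibre of a map $Y'\to K(\pi,m+1)$ from the previous stage, with $\pi$ and $m$ as in 2.2.2.

By 2.1.1, the morphism $C^*(Y')\to C^*(Y'')$ is a base change of the augmentation of $C^*(K(\pi,m+1))$. It is therefore $n$-rigid. We conclude by induction along the tower, using 2.2.1. ∎

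### 2.3. Augmentations of highly connected algebras

**2.3.1. Lemma.** *Let $Q$ be an $E_n$-algebra over $k$ such that $H^0Q=k$ and $H^iQ=0$ for all other $i<n$. Then $\operatorname{Map}_n(Q,k)$ is nonempty and $(n-1)$-connected.*

*Proof.* We work with a $\Sigma$-free chain model of $E_n$ which is $k$ in arities $0$ and $1$, such as the $n$th stage of the Barratt–Eccles operad.

The configuration space of $r\ge1$ points in $\mathbb R^n$ is equivariantly equivalent to a free $\Sigma_r$-CW complex of dimension $(n-1)(r-1)$ [BZ]. Consider the free $E_n$-algebra on a graded vector space concentrated in degrees $\ge n$. Its part with $r$ factors has cohomology in degrees at least
$$rn-(n-1)(r-1)=n+r-1 .\tag{2.2}$$

We construct cofibrant algebras $k=Q_{-1}\subset Q_0\subset Q_1\subset\cdots$ over $Q$. Each $Q_j$ is obtained from $Q_{j-1}$ by freely adjoining a space of generators $V_j$ in degrees $\ge n$, with $dV_j\subset Q_{j-1}$.

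For any sequence of this form, the inclusion of the subcomplex $Q_{j-1}\oplus V_j$ in $Q_j$ is a cohomology isomorphism in degrees $\le n$. To see this, give each generator a positive weight, larger than the weights of the monomials in its differential. This defines an exhaustive increasing filtration of $Q_j$ whose graded object is a free algebra. The graded object of $Q_j/(Q_{j-1}\oplus V_j)$ is a direct summand of the part with at least two factors. By (2.2), this quotient has no cohomology in degrees $\le n$.

Take $V_0=\bigoplus_{i\ge n}H^iQ$, with zero differential, and map it to representing cocycles. Then $H^*Q_0\to H^*Q$ is onto, and it is bijective in degrees $\le n$.

Suppose that $Q_j$ has these two properties. The kernel $K_j$ of $H^*Q_j\to H^*Q$ lies in degrees $\ge n+1$. Let $V_{j+1}$ have one generator for each element of a basis of $K_j$, with a representative of that element as differential. The morphism to $Q$ extends over these generators.

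The classes which we kill are linearly independent and have degree $\ge n+1$. Hence $Q_j\oplus V_{j+1}$ has the same cohomology as $Q_j$ in degrees $\le n$. The same is then true of $Q_{j+1}$, and the induction continues. We obtain $\operatorname{colim}_jQ_j\simeq Q$.

The space $\operatorname{Map}_n(Q_0,k)=\operatorname{Map}_{D(k)}(V_0,k)$ is $(n-1)$-connected. We also have fibre sequences
$$\operatorname{Map}_n(Q_{j+1},k)\to\operatorname{Map}_n(Q_j,k)\to\operatorname{Map}_{D(k)}(K_j,k),$$
in which the last space is $n$-connected. Thus $\operatorname{Map}_n(Q,k)$ is the limit of a tower of $(n-1)$-connected spaces whose transition maps are onto on $\pi_n$. The Milnor exact sequence gives the conclusion. ∎

**2.3.2. Proof of Theorem 2.A(b).** Put $A=C^*(Y;k)$ and $P=C^*(\tau Y;k)$. For a commutative $k$-algebra $R$, write $\Phi(R)=\operatorname{Map}_n(R,k)$.

The algebra $P$ is $n$-rigid, by (a) and base change. By Theorem 1.A(b) and 2.1.2, we have
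$$\Phi(P)\simeq(\tau Y)_p .\tag{2.3}$$
This space is connected. It therefore suffices to study the fibre of $\Phi(A)\to\Phi(P)$ over the augmentation given by a base point.

The pushout $A\otimes_Pk$ is the geometric realization of the simplicial commutative algebra $A\otimes P^{\otimes\bullet}$, whose terms are coproducts. The forgetful functor to $E_n$-algebras preserves geometric realizations. By Theorem 1.A(a), the canonical maps $\Phi(A\otimes P^{\otimes j})\to\Phi(A)\times\Phi(P)^j$ are equivalences. Hence
$$\Phi(A\otimes_Pk)\simeq\operatorname{Tot}\bigl(\Phi(A)\times\Phi(P)^{\bullet}\bigr)\simeq\Phi(A)\times_{\Phi(P)}*\,.$$

Since $Y$ is nilpotent, 2.1.1 identifies $A\otimes_Pk$ with the cochain algebra of the fibre of $Y\to\tau Y$. This fibre is $(n-1)$-connected, so Lemma 2.3.1 applies. ∎

### 2.4. Proof of Theorem B

Keep the notation of 2.3.2. As $Y$ is nilpotent of finite type, $(\tau Y)_p$ is the $(n-1)$-type of $Y_p$. By naturality, the composite
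$$Y_p\to\Phi(A)\to\Phi(P)\simeq(\tau Y)_p$$
is the Postnikov projection. By Theorem 2.A(b), the second map exhibits $(\tau Y)_p$ as the $(n-1)$-type of $\Phi(A)$. This proves (a).

If $\dim X<n$, then the sets $[X,Y_p]$ and $[X,\Phi(A)]$ both map bijectively to $[X,(\tau Y)_p]$. If $Y=\tau Y$, then $Y_p\simeq\Phi(A)$ by (2.3). In both cases, (b) follows from (2.1). ∎

## 3. Integral cochains

### 3.1. Introduction

In this section $n\ge2$, and cochains have integer coefficients. We prove the following realization theorem and deduce Theorem A from it.

**Theorem 3.A.** *Let $X$ and $Y$ be nilpotent spaces of finite type. Put $N=n+1$ if $Y$ is simply connected, and $N=n$ otherwise. For every morphism of $E_n$-algebras $f:C^*(Y)\to C^*(X)$, there is a map $u:X^{(N)}\to Y$ on the $N$-skeleton such that $u^*$ is chain homotopic to the composite*
$$C^*(Y)\xrightarrow{\ f\ }C^*(X)\to C^*(X^{(N)}).$$

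Theorem C does not apply directly, because the rational cochains of an $(n-1)$-type need not be $n$-rigid. We treat the rational part by formality, and we glue it to the $p$-adic parts along the arithmetic square, as in [M2]. We use the following two results.

**3.1.1. Fact** (formality over $\mathbb Q$; see [F2] for $n=2$ and [FW] for $n\ge3$). *The rational chain operad of little $n$-discs, arity zero included, is connected to its homology by a zigzag of quasi-isomorphisms of operads which induces the identity in homology.*

**3.1.2. Fact** (Mandell [M2, Introduction]). *For nilpotent spaces of finite type $X$ and $Y$, there is a function*
$$\epsilon:\pi_0\operatorname{Map}_\infty(C^*(Y),C^*(X))\to[X,Y],$$
*natural in $X$ and $Y$, which is a left inverse of the cochain functor. The morphisms $h$ and $\epsilon(h)^*$ induce the same map in integral cohomology.*

### 3.2. From $E_n$-morphisms to $E_\infty$-morphisms

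**3.2.1. Observation.** *The forgetful functor from commutative algebras to $E_n$-algebras in $D(\mathbb Q)$ has a left inverse $s$.*

*Proof.* Over $\mathbb Q$, these $\infty$-categories are presented by algebras over the corresponding chain operads, and quasi-isomorphic operads give equivalent $\infty$-categories [Hi].

After truncation, the zigzag of 3.1.1 consists of non-negatively graded chain operads. It is compatible with their projections onto $H_0$, which is the commutative operad. The forgetful functor is thus identified with restriction along the projection $H_*(E_n)\to H_0(E_n)$. Let $s$ be restriction along the inclusion of operads $H_0(E_n)\subset H_*(E_n)$. ∎

**3.2.2. Lemma.** *Let $A$ and $T$ be commutative algebras in $D(\mathbb Z)$. Assume that $A\otimes\mathbb F_p$ is $n$-rigid over $\mathbb F_p$ for every prime $p$. For every $E_n$-morphism $h:A\to T$, there is an $E_\infty$-morphism $h':A\to T$ which induces the same map as $h$ on $H^*(-;\mathbb Z/m)$ for all $m\ge2$.*

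*Proof.* Let $\widehat T=\prod_pT_p$ be the product of the derived $p$-completions of $T$. The arithmetic square gives a pullback of commutative algebras
$$T\simeq\widehat T\times_{\widehat T\otimes\mathbb Q}(T\otimes\mathbb Q).$$
Thus $h$ consists of $E_n$-morphisms $\widehat h:A\to\widehat T$ and $h_{\mathbb Q}:A\to T\otimes\mathbb Q$, together with a homotopy between their composites to $\widehat T\otimes\mathbb Q$.

Equivalences of $p$-complete complexes are detected modulo $p$. Hence the $p$-completion of $A$ is $n$-rigid in the category of $p$-complete complexes. By Theorem C, applied in this category for each $p$, the morphism $\widehat h$ lifts to an $E_\infty$-morphism $\widehat h'$.

Consider the two resulting morphisms $A\otimes\mathbb Q\to\widehat T\otimes\mathbb Q$, induced by $\widehat h'$ and by $h_{\mathbb Q}$. They are homotopic as $E_n$-morphisms. Apply $s$ to this homotopy. The functor $s$ fixes $E_\infty$-morphisms up to homotopy, in particular the morphism induced by $\widehat h'$ and the morphism $T\otimes\mathbb Q\to\widehat T\otimes\mathbb Q$. We therefore obtain an $E_\infty$-homotopy between the morphisms induced by $\widehat h'$ and by $s(h_{\mathbb Q})$.

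These data define an $E_\infty$-morphism $h':A\to T$. The composites of $h$ and $h'$ with $T\to\widehat T$ are homotopic as chain maps. Since $T\otimes\mathbb Z/m\simeq\widehat T\otimes\mathbb Z/m$, the conclusion follows. ∎

### 3.3. From $E_\infty$-morphisms to maps

**3.3.1. Observation.** *Let $A,T\in D(\mathbb Z)$ have finitely generated cohomology in each degree. Two morphisms $A\to T$ which agree on $H^*(-;\mathbb Z/m)$ for all $m\ge2$ are homotopic.*

*Proof.* The complex $A$ is a direct sum of complexes $\mathbb Z[-i]$ and $\mathbb Z/m[-i]$. A morphism from $\mathbb Z[-i]$ is an element of the finitely generated group $H^iT$, which is detected by its reductions modulo $m$. A morphism from $\mathbb Z/m[-i]$ is an element of $H^{i-1}(T;\mathbb Z/m)$, namely the image of the canonical class of $H^{i-1}(\mathbb Z/m[-i];\mathbb Z/m)$. ∎

**3.3.2. Claim.** *In the situation of 3.1.2, the morphisms $h$ and $\epsilon(h)^*$ agree on $H^*(-;\mathbb Z/m)$ for all $m\ge2$.*

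*Proof.* Let $L$ be the Moore space $S^2\cup_me^3$. Consider the $E_\infty$-morphism
$$h\otimes1:C^*(Y\times L)\simeq C^*(Y)\otimes C^*(L)\longrightarrow C^*(X)\otimes C^*(L)\simeq C^*(X\times L).$$
By naturality with respect to the projections, the two components of $\epsilon(h\otimes1)$ are $\epsilon(h)\circ\mathrm{pr}_X$ and $\mathrm{pr}_L$. Hence $\epsilon(h\otimes1)=\epsilon(h)\times1$.

It follows that $h\otimes1$ and $\epsilon(h)^*\otimes1$ agree in integral cohomology. As $C^*(L)\simeq\mathbb Z\oplus\mathbb Z/m[-3]$, this proves the claim. ∎

**3.3.3. Lemma.** *Let $f$ be as in Theorem 3.A and let $q:Y\to\tau Y$ be the Postnikov projection. There is a map $g:X\to\tau Y$ such that $g^*$ is chain homotopic to $f\circ q^*$.*

*Proof.* The space $\tau Y$ is nilpotent of finite type, so $C^*(\tau Y)\otimes\mathbb F_p\simeq C^*(\tau Y;\mathbb F_p)$. This algebra is $n$-rigid by Theorem 2.A(a). Apply Lemma 3.2.2 to $h=f\circ q^*$ and put $g=\epsilon(h')$. By 3.3.2, the morphisms $g^*$ and $h$ agree in cohomology modulo $m$ for all $m$. We conclude by 3.3.1. ∎

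### 3.4. The lifting to $Y$

The last step is classical obstruction theory. For a space $W$, let $\mathbb Z[W]$ be the realization of the free abelian group on its singular simplicial set. Its homotopy groups are the homology groups of $W$. Homotopy classes of maps $W'\to\mathbb Z[W]$ correspond to homotopy classes of chain maps $C_*(W')\to C_*(W)$. Form the homotopy pullback
$$E=\tau Y\times_{\mathbb Z[\tau Y]}\mathbb Z[Y].$$

**3.4.1. Claim.** *The natural map $Y\to E$ is $N$-connected.*

*Proof.* This is a map over $\tau Y$. On the $i$th homotopy groups of the fibres, it induces the relative Hurewicz homomorphism
$$\pi_{i+1}(\tau Y,Y)\to H_{i+1}(\tau Y,Y).$$
The pair $(\tau Y,Y)$ is $n$-connected. Both groups therefore vanish for $i<n$, and the homomorphism is onto for $i=n$.

If $Y$ is simply connected, then the homomorphism is bijective for $i=n$. It is also onto for $i=n+1$. Indeed, let $W$ be the homotopy cofibre of $q$. The map $\pi_{n+2}(\tau Y,Y)\to\pi_{n+2}(W)$ is onto by the Blakers–Massey theorem. The map $\pi_{n+2}(W)\to H_{n+2}(W)$ is onto because $W$ is $n$-connected. ∎

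**3.4.2. Proof of Theorem 3.A.** Since the spaces have finite type, $f$ is dual to a morphism $\phi:C_*(X)\to C_*(Y)$ in $D(\mathbb Z)$. Lemma 3.3.3 gives a chain homotopy $q_*\phi\simeq g_*$. The map $g$, the chain map $\phi$ and this homotopy define a map $X\to E$.

By 3.4.1, its restriction to $X^{(N)}$ lifts, up to homotopy, to a map $u:X^{(N)}\to Y$. Projecting to $\mathbb Z[Y]$ shows that $u_*$ is chain homotopic to the restriction of $\phi$. Dualizing gives the theorem. ∎

**3.4.3. Proof of Theorem A.** Apply Theorem 3.A to an equivalence $f$. The map $u$ is then bijective on $H_i$ for $i<N$ and onto on $H_N$.

The spaces $X^{(N)}$ and $X$ have the same $(N-1)$-type. Hence $u$ induces a map from the $(N-1)$-type of $X$ to that of $Y$. This map is bijective on $H_i$ for $i<N$. It is onto on $H_N$, because $H_N(Y)$ maps onto the $N$th homology group of the $(N-1)$-type of $Y$.

Dror's Whitehead theorem [Dr] states that a map of nilpotent spaces with these homological properties is bijective on $\pi_i$ for $i<N$. The two $(N-1)$-types are therefore equivalent.

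If $\dim X\le N$, then $u$ is defined on $X$ and is a homology equivalence. By the same theorem, it is a homotopy equivalence. Taking $N=n$ gives (a), and taking $N=n+1$ gives (b). ∎

### 3.5. On the bounds

By [HL], the cochains of an $n$-fold suspension, with any commutative coefficient ring, are equivalent as an $E_n$-algebra to the trivial square-zero extension of that ring by the reduced cochain complex. This limits our statements in two ways.

First, every scalar of $k$ is the action on $H^n$ of an $E_n$-endomorphism of $C^*(S^n;k)$. A map $S^n\to(S^n)_p$ acts by an element of $\mathbb F_p$. Thus the dimension bound of Theorem B(b) is optimal.

Second, the spaces $\Sigma^n\mathbb{CP}^2$ and $S^{n+2}\vee S^{n+4}$ have equivalent $E_n$-algebras of integral cochains, although $Sq^2$ distinguishes them. Thus the bound $n+1$ of Theorem A(b) cannot be raised beyond $n+3$.
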